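\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\uu}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\tom}{\tilde\omega}
\newcommand{\s}{\sigma}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Response solutions for arbitrary quasi-periodic perturbations: a sharp condition on the frequency vector}
\author{Claude}
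\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rotator driven by a small analytic quasi-periodic force is known to have a response solution, with no non-degeneracy assumption, if the frequency vector is Bryuno. We replace the Bryuno condition by a geometric one, which is strictly weaker for three or more frequencies. We prove that the new condition is necessary and sufficient for response solutions to exist with an arbitrarily small loss of analyticity. It is also necessary and sufficient for the convergence of the Lindstedt series of translation-invariant forcings. The existence theorem covers reversible systems of any number of rotators and the maximal tori of mechanical systems. For two rotators without a symmetry we show that it fails.
\end{abstract}

\section{Introduction}

Consider $r\ge1$ rotators driven by a quasi-periodic force,
\begin{equation}\label{eq}
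\ddot\be=-\e\,\partial_\be f(\om t,\be),\qquad \be\in\TT^r,\quad \TT=\RR/2\pi\ZZ .
\end{equation}
Here $f:\TT^d\times\TT^r\to\RR$ is analytic, $d\ge2$, the components of $\om\in\RR^d$ are rationally independent and $\e$ is small. A \emph{response solution} is a solution $\be(t)=\be_0+b(\om t)$, with $b:\TT^d\to\RR^r$ continuous and of zero average. It describes a $d$-dimensional invariant torus of the Hamiltonian $\om\cdot A+\frac12B^2+\e f(\al,\be)$. Thus (\ref{eq}) is a model for the persistence of resonant tori.

If $f$ is arbitrary, the choice of $\be_0$ affects the small divisors on every scale. Cheng \cite{Ch} treated this difficulty for tori of codimension one in convex systems. Non-convex classes are studied in \cite{PK} and, in any codimension, in \cite{T}. These works concern Diophantine vectors. For (\ref{eq}), Corsi and Gentile proved that a response solution exists for all small $\e$ if $r=1$ and $\om$ is a Bryuno vector \cite{CG1}; see \cite{CG2} for more general one-dimensional systems. In \cite{CG3} they extended the result to any $r$ when $f$ is even in $\al$. It is natural to ask whether the Bryuno condition is the right one, and whether the parity assumption can be dropped.

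With two frequencies the Bryuno condition is optimal in several related problems \cite{Y,D,BG,B}. With more frequencies, Argentieri and Corsi \cite{AC} found a weaker sufficient condition for the linearisation of diffeomorphisms of the torus. To our knowledge the idea of letting the loss of analyticity depend on the direction originates there. The optimal condition for $d\ge3$ is described as largely open in \cite{CLGMM}.

We give a condition on $\om$ under which the theorems of \cite{CG1,CG3} hold with an arbitrarily small loss of analyticity, and we prove that it is also necessary for this conclusion. For $d\ge3$ it is satisfied by some non-Bryuno vectors. We also prove that the same conclusion is false for general forcings when $r\ge2$.

The existence proof uses no diagrams. It is a slowly converging iteration in the spirit of R\"ussmann and P\"oschel \cite{P}, in which the resonant modes are made small by changing the norm, as in \cite{K}. The linearised equation is solved in a moving frame, as in \cite{SZ}, and $\be_0$ is selected through the averaged Lagrangian, as in \cite{CG3}. The necessity proof turns bounds on a series with positive coefficients, of the kind studied by Davie \cite{D}, into convex bodies. Its passage from real to complex forcings is related to the use of potential theory in \cite{PM}.

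\section{Results}\label{sec:res}

For $x\in\RR^d$ write $|x|=\max_j|x_j|$, and let $\uu_1,\dots,\uu_d$ be the standard basis. Set
\[
R_n=R_n(\om)=\{\nu\in\ZZ^d\setminus\{0\}:|\om\cdot\nu|\le2^{-n}\},\qquad N_n=\min_{\nu\in R_n}|\nu| .
\]
The Bryuno condition reads $\sum_m2^{-m}\log(1/\al_m)<\infty$, where $\al_m=\min_{0<|\nu|\le2^m}|\om\cdot\nu|$. It is equivalent to $\sum_n1/N_n<\infty$, because $1/N$ is comparable to $\sum_{2^m\ge N}2^{-m}$ and $\#\{n\ge0:N_n\le2^m\}=\log_2(1/\al_m)+O(1)$.

Let $h_n\ge h_{n+1}\ge\dots$ be seminorms on $\RR^d$. We say that the sequence \emph{serves} the pair $(k,\nu)$ if
\[
h_k(\nu)-h_{k+1}(\nu)\ge1,
\]
and that it has \emph{cost} $\s$ if $h_n\le\s|\cdot|$. Let $\BB_{n,m}(\om)$ be the infimum of the costs of the sequences which serve all pairs with $n\le k<m$ and $\nu\in R_k$. Put $\BB_n=\BB_{n,\infty}$. By Ascoli's theorem, $\BB_n=\sup_{m<\infty}\BB_{n,m}$.

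\begin{hyp}\label{h1}
$\BB_n(\om)\to0$ as $n\to\infty$.
\end{hyp}

The $h_k$ are the support functions of shrinking convex bodies, which one should think of as the imaginary parts of analyticity domains. Each resonance cuts the body only in its own direction.

\begin{rmk}\label{r:cost}
The sum of two sequences serves the pairs served by either, and the costs add. All pairs with $k\in I$ and $|\nu|\ge\ell_k$ are served at cost $\sum_{k\in I}1/\ell_k$, by taking $h_k=|\cdot|\sum_{l\in I,\,l\ge k}1/\ell_l$. Hence Bryuno vectors satisfy Hypothesis \ref{h1}. Also $m-n\le\BB_nN_m$ for $m>n$, so Hypothesis \ref{h1} implies
\begin{equation}\label{R}
N_n/n\to\infty,\qquad\text{that is}\qquad |\om\cdot\nu|\ge\ee^{-o(|\nu|)} .
\end{equation}
\end{rmk}

\begin{hyp}\label{h2}
One of the following holds:
\emph{(a)} $r=1$;
\emph{(b)} $f(-\al,\be)=f(\al,\be)$;
\emph{(c)} $f(\al,\be)=g(\al+\Xi\be)$ for an integer $d\times r$ matrix $\Xi$.
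\end{hyp}

A \emph{weight} is an even subadditive function $w:\ZZ^d\to[0,\infty)$ with $w(0)=0$. For $\xi>0$ define, in terms of Fourier coefficients,
\[
\|b\|_w=\sum_{\nu}|b_\nu|\ee^{w(\nu)},\qquad \|f\|_{w,\xi}=\sum_{\nu,k}|f_{\nu,k}|\ee^{w(\nu)+\xi|k|}.
\]
On $\mathbb C^r$ we use the Euclidean norm, and on matrices the operator norm. Every analytic $f$ has $\|f\|_{h,\xi}<\infty$ for some norm $h$ and some $\xi>0$.

\begin{theorem}\label{t:main}
Assume Hypothesis \ref{h1}. For every norm $h$ on $\RR^d$, every $\xi>0$ and every $\kappa\in(0,1)$ there is $\e_0>0$ with the following property. If $f$ satisfies Hypothesis \ref{h2} and $\|\e f\|_{h,\xi}\le\e_0$, then (\ref{eq}) has a response solution with $\|b\|_{\kappa h}\le1$.
\end{theorem}

The solution we construct satisfies $\|b\|_{\kappa h}\to0$ as $\e\to0$. Cases (a) and (b) contain the existence theorems of \cite{CG1} and \cite{CG3}. Case (c), with $r=d$ and $\Xi=I$, gives an analytic KAM torus with frequency vector $\om$ for $\frac12p^2+\e g(q)$.

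\begin{theorem}\label{t:arith}
For $d=2$, Hypothesis \ref{h1} is equivalent to the Bryuno condition. For every $d\ge3$ it is strictly weaker.
\end{theorem}

By the \emph{Lindstedt series} we mean the formal solution $b=\sum_{k\ge1}\e^kb^{(k)}$ of (\ref{eq}) with $\be_0=0$ and continuous zero-average coefficients. We say that it \emph{converges} if it exists and $\sup|b^{(k)}|\le C^k$ for some $C$.

\begin{theorem}\label{t:nec}
Let $r=1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\om$ satisfies Hypothesis \ref{h1}.
\item[(ii)] The conclusion of Theorem \ref{t:main} holds.
\item[(iii)] The Lindstedt series of $f=g(\al+\be\uu_j)$ converges for every real-analytic $g$ and every $j$.
\end{enumerate}
\end{theorem}

Parity is used in \cite{CG3} to obtain a cancellation, which is conjectured there to hold in general. The next result shows that Hypothesis \ref{h2} cannot be removed from Theorem \ref{t:main}, however small $\kappa$ is.

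\begin{theorem}\label{t:counter}
Let $r\ge2$ and assume Hypothesis \ref{h1}. Fix a norm $h$ and $\xi,\kappa>0$. There are real trigonometric polynomials $f$, with $\|f\|_{h,\xi}$ arbitrarily small, for which (\ref{eq}) with $\e=1$ has no response solution with $\|b\|_{\kappa h}\le1$.
\end{theorem}

\begin{rmk}
The two negative statements on response solutions concern a prescribed analyticity domain. We do not decide whether a solution with a thinner domain, or a merely continuous one, can fail to exist whenever Hypothesis \ref{h1} or \ref{h2} is dropped. Statement (iii) involves no prescribed domain.
\end{rmk}

Theorem \ref{t:main} is proved in Sections \ref{sec:lin} and \ref{sec:it}, Theorem \ref{t:nec} in Sections \ref{sec:n1} and \ref{sec:n2}, Theorem \ref{t:counter} in Section \ref{sec:c} and Theorem \ref{t:arith} in the Appendix. From now on we absorb $\e$ into $f$. A prime denotes $\partial=\om\cdot\partial_\al$, and $\av{\cdot}$ is the average over $\TT^d$.

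\section{Weights and multiscale analysis}\label{sec:lin}

We shall prove the following quantitative statement.

\begin{prop}\label{p:main}
There are an absolute constant $K\ge1$ and an integer $n_*=n_*(r,\xi)$ with the following property. Let $n_0\ge n_*$, and let $w_{n_0}\ge w_{n_0+1}\ge\dots$ be weights with limit $w_\infty$, such that $w_n-w_{n+1}\ge K$ on $R_n$. If $f$ satisfies Hypothesis \ref{h2} and $\|f\|_{w_{n_0},\xi}<2^{-21n_0}$, there is a response solution with $\|b\|_{w_\infty}\le2^{-n_0}$. In case \emph{(c)} one may take $\be_0=0$ and $f$ complex, and $b$ depends holomorphically on $f$.
\end{prop}

Theorem \ref{t:main} follows by taking $w_n=\kappa h+Kh_n$, with $n_0$ so large that $Kh_{n_0}\le(1-\kappa)h$. The implications (i)$\Rightarrow$(ii) and (i)$\Rightarrow$(iii) of Theorem \ref{t:nec} follow as well.

\begin{rmk}
Analyticity in $\al$ is not needed in Proposition \ref{p:main}. If $|\om\cdot\nu|\ge\gamma|\nu|^{-\tau}$, one can take $w_n(\nu)=s\log(1+(\gamma2^n)^{-1/\tau}|\nu|)$ with $s\log(2/(1+2^{-1/\tau}))\ge K$. So finitely many derivatives in $\al$ suffice for Diophantine vectors.
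\end{rmk}

Put $\Lambda=\ee^K\ge32$, $\eta_n=2^{-n}/\Lambda$ and $\|\cdot\|_n=\|\cdot\|_{w_n}$. These are Banach algebra norms. Let $Q_n$ be the projection on the modes in $R_n$, and $P_n$ the projection on the modes with $|\om\cdot\nu|>2^{-n}$.

\begin{lemma}\label{l:hist}
If $g=\sum_{k=n_0}^{n-1}g_k$ and $\|g_k\|_k\le\eta_k^4$, then $\|Q_ng\|_n\le\eta_n^4$ and $\|\partial^{-1}P_ng\|_n\le\eta_{n_0}$.
\end{lemma}

\begin{proof}
The sets $R_n$ decrease, so $\|Q_ng_k\|_n\le\Lambda^{k-n}\eta_k^4=(16/\Lambda)^{n-k}\eta_n^4$. If $2^{-j-1}<|\om\cdot\nu|\le2^{-j}$ with $k\le j<n$, then
\[
|\om\cdot\nu|^{-1}\ee^{w_n(\nu)-w_k(\nu)}\le2^{j+1}\Lambda^{k-j-1}\le2^k.
\]
The bound $2^k$ also holds if $|\om\cdot\nu|>2^{-k}$. Hence $\|\partial^{-1}P_ng_k\|_n\le2^k\eta_k^4$. Now sum over $k$.
\end{proof}

The next lemma inverts a regularised linearised operator. In it $\|\cdot\|=\|\cdot\|_w$ for an arbitrary weight $w$.

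\begin{lemma}\label{l:lin}
There are absolute constants $c,C>0$ with the following property. Let $0<\eta\le1$, and let $M$ be a constant real symmetric matrix with $-\eta^2/2\le M\le1$. Let $W,\Phi,Z$ be matrix functions with $\av\Phi=I$ and $\|W\|+\|\Phi''\|<\infty$. Set $L=-\partial^2+W$ and $J=\Phi'^T\Phi-\Phi^T\Phi'$, and suppose that
\begin{equation}\label{linhyp}
\|\Phi-I\|+\|Z\|\le c,\qquad \|L\Phi-M\|+\|\Phi-I-Z'\|\le c\eta^2,\qquad \|J-Z^TM+MZ\|\le c\eta .
\end{equation}
Then for each zero-average $e$ with $\|e\|<\infty$ there is a unique zero-average $v$, with $\|v\|+\|v''\|<\infty$, such that $(L+\eta^2)v+e$ is constant. Moreover
\[
v=\Phi\,(y-\av{\Phi y}),\qquad \av y=0,\qquad \eta\|y\|+\|y'\|\le C\|e\|/\eta .
\]
\end{lemma}

\begin{proof}
Every zero-average $v$ is uniquely of the form $\Phi\hat y$, with $\hat y=y-\av{\Phi y}$ and $\av y=0$. Put $G=\Phi^T\Phi$, $Y=(\Phi-I-Z')^T$, $\Omega=(M+\eta^2)^{1/2}$ and $\|y\|_*=\|y'\|+\|\Omega y\|$. Note that $\Omega\ge\eta/\sqrt2$, $|M\Omega^{-1}|\le1$ and $|\av{\Phi y}|\le c\|y\|$. The Leibniz rule gives
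\[
\Phi^TL(\Phi\hat y)=-(Gy')'+Jy'+\Phi^T(L\Phi)\hat y .
\]
Write the unknown constant as $\mu-M\av{\Phi y}$. After multiplication by $\Phi^T$ the equation becomes
\begin{equation}\label{liny}
(-\partial^2+\Omega^2)y+(T_1y)'-MZy'+T_0y+\Phi^Te=\mu+(Z^T\mu)'+Y\mu ,
\end{equation}
where
\begin{align*}
T_1y&=(I-G)y'+Z^TMy,\\
T_0y&=(J-Z^TM+MZ)y'+YMy+\Phi^T(L\Phi-M)\hat y+\eta^2(G\hat y-y).
\end{align*}
By (\ref{linhyp}), $\|T_1y\|+\|Zy'\|+\|T_0y\|/\eta\le Cc\|y\|_*$.

The average of (\ref{liny}) gives $\mu=\av{T_0y-MZy'+\Phi^Te}$, so $|\mu|\le C(c\|y\|_*+\|e\|)$. The rest of (\ref{liny}) says that $(-\partial^2+\Omega^2)y$ is the zero-average part of $g_0+g_1'+Mg_2$, where
\[
g_0=Y\mu-T_0y-\Phi^Te,\qquad g_1=Z^T\mu-T_1y,\qquad g_2=Zy' .
\]
Estimating mode by mode,
\[
\|(-\partial^2+\Omega^2)^{-1}(g_0+g_1'+Mg_2)\|_*\le C(\|g_0\|/\eta+\|g_1\|+\|g_2\|)\le C(c\|y\|_*+\|e\|/\eta).
\]
For small $c$ this is a contraction in $y$, and its fixed point satisfies the stated bound. The equation then gives $\|v''\|<\infty$.
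\end{proof}

\section{Convergence of the iteration}\label{sec:it}

In this section $C$ denotes absolute constants. The constants in $O(\cdot)$ may depend on $r$, $\xi$ and $K$, and $n_0$ is large compared with them.

We construct non-empty compact sets $\TT^r=S_{n_0}\supset S_{n_0+1}\supset\dots$. Let $\DD_n$ be the open complex $\eta_n^3$-neighbourhood of $S_n$. We also construct zero-average functions $b_n(\al;\be)$, holomorphic in $\be\in\DD_n$, starting from $b_{n_0}=0$. Put $u_n=\be+b_n$ and define $\lambda_n$, $e_n$, $V_n$, $m_n$ by
\begin{gather*}
-u_n''-\partial_\be f(\cdot,u_n)=\lambda_n(\be)+e_n,\qquad\av{e_n}=0,\\
V_n(\be)=\av{\tfrac12u_n'\cdot u_n'-f(\cdot,u_n)},\qquad m_n=\min_{S_n}V_n .
\end{gather*}
The inductive assumptions are the following.
\begin{enumerate}
\item[(A1)] $\|e_n\|_n\le\eta_n^{20}$ on $\DD_n$.
\item[(A2)] $b_n=\sum_{k<n}v_k$, with $\|v_k\|_k+\|v_k''\|_k\le\eta_k^{17}$ on $\DD_{k+1}$.
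\item[(A3)] $V_n\ge m_n+\eta_n^{10}/2$ on the boundary of $S_n$ in $\TT^r$.
\item[(A4)] $b_n$ is real for real $\be$. In case (b) it is even in $\al$. In case (c), $b_n(\al;\be+\gamma)=b_n(\al+\Xi\gamma;\be)$ for $\gamma\in\RR^r$.
\end{enumerate}
They hold for $n=n_0$. In case (c), $V_n$ is constant by (A4). There we take $S_n=\TT^r$ and discard (A3) and the reality of $b_n$, so that $f$ may be complex.

Assume (A1)--(A4) at step $n$, and write $\eta=\eta_n$ and $\Phi=\partial_\be u_n$. If $|\mathrm{Im}\,\be|+\|b\|_n\le\xi/2$, the algebra property gives $\|\partial_\be^jf(\cdot,\be+b)\|_n=O(2^{-21n_0})$ for $j\le3$. On the $\eta^3/2$-neighbourhood of $S_n$, Cauchy estimates give
\begin{equation}\label{cauchy}
\|\partial_\be^jv_k\|_k+\|\partial_\be^jv_k''\|_k=O(\eta_k^{17-3j}),\qquad j\le3,\quad k<n .
\end{equation}
Hence the second and third derivatives of $V_n$ have norm at most $1$ there. Integration by parts gives
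\begin{equation}\label{grad}
\partial_\be V_n=\lambda_n+\av{\Phi^Te_n}.
\end{equation}
Outside case (c) define
\[
S_{n+1}=\{\be\in S_n:V_n(\be)\le m_n+\eta_{n+1}^{10}\}.
\]
By (A3) this set lies in the interior of $S_n$.

\begin{lemma}\label{l:hess}
One has $\partial_\be^2V_n\ge-\eta^3$ on $S_{n+1}$.
\end{lemma}

\begin{proof}
Otherwise there are $\be\in S_{n+1}$ and a unit vector $\zeta$ with $\zeta\cdot\partial^2_\be V_n(\be)\zeta<-\eta^3$ and $\zeta\cdot\partial_\be V_n(\be)\le0$. For $0\le\tau\le\eta^3$, as long as the segment $\be+\tau\zeta$ stays in $S_n$, Taylor's formula gives $V_n(\be+\tau\zeta)\le V_n(\be)-\eta^3\tau^2/3$. By (A3) the segment never meets the boundary of $S_n$. At $\tau=\eta^3$ we get $V_n\le m_n+\eta^{10}-\eta^9/3<m_n$, which is impossible.
\end{proof}

\begin{lemma}\label{l:hyp}
For every $\be\in\DD_{n+1}$, the operator $L=-\partial^2-\partial_\be^2f(\cdot,u_n)$ and the matrix $\Phi$ satisfy the assumptions of Lemma \ref{l:lin} in the norm $\|\cdot\|_n$.
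\end{lemma}

\begin{proof}
Let $M$ be the Hessian of $V_n$ at a point of $S_{n+1}$ nearest to $\be$. In case (c) this is $M=0$. By Lemma \ref{l:hess}, $-\eta^3\le M\le1$. Differentiating the definition of $e_n$ gives $L\Phi=\partial_\be\lambda_n+\partial_\be e_n$. By (A1), (\ref{grad}) and Cauchy estimates,
\[
L\Phi=\partial_\be^2V_n(\be)+O(\eta^{17})=M+O(\eta^3).
\]
Clearly $\av\Phi=I$. By (\ref{cauchy}), $\Phi-I$ is small, and Lemma \ref{l:hist} applies to $\Phi-I$ and to $J$, both written as telescopic sums. Take $Z=\partial^{-1}P_n\Phi$. Then
\[
\|Z\|_n\le\eta_{n_0},\qquad \|\Phi-I-Z'\|_n=\|Q_n\Phi\|_n\le\eta^4,\qquad\|Q_nJ\|_n\le\eta^4 .
\]

It remains to bound $X=J-Z^TM+MZ$. Since $\partial_\be^2f$ is symmetric, $J'=\Phi^TL\Phi-(L\Phi)^T\Phi$. Therefore
\[
X'=(Q_n\Phi)^TM-MQ_n\Phi+O(\eta^3)=O(\eta^3),
\]
and $\|P_nX\|_n=O(\eta^2)$. Moreover $Q_nX=Q_nJ$ and $\av X=\av J$.

Finally, $\av J=0$. In case (a), $J=0$. In case (b), $J$ is odd. In case (c), the averages $a_j=\av{u_n'\cdot\partial_{\be_j}u_n}$ do not depend on $\be$, and $\av{J_{ij}}=\partial_{\be_i}a_j-\partial_{\be_j}a_i$. Hence $\|X\|_n=O(\eta^2)$.
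\end{proof}

\begin{lemma}
Let $v_n$ be given by Lemma \ref{l:lin} with $e=e_n$, and put $b_{n+1}=b_n+v_n$. If $K$ is a large enough absolute constant, then \emph{(A1)--(A4)} hold at step $n+1$.
\end{lemma}

\begin{proof}
The function $v_n$ is obtained by inverting an operator that is holomorphic in $\be$, so it is holomorphic in $\be$. By uniqueness it has the symmetries in (A4). We have $\|v_n\|_n\le C\eta^{18}$, and the equation gives $\|v_n''\|_n\le C\eta^{18}$. This proves (A2).

Treating the two kinds of modes separately,
\[
\|y\|_{n+1}\le2^n\|y'\|_n+\Lambda^{-1}\|Q_ny\|_n\le C\eta^{18}/\Lambda .
\]
Hence $\|v_n\|_{n+1}\le C\eta^{18}/\Lambda$. By Taylor's formula, $e_{n+1}=-\eta^2v_n+O(\|v_n\|_n^2)$. So
\[
\|e_{n+1}\|_{n+1}\le C\eta^{20}/\Lambda+O(\eta^{36})\le2^{-20}\eta^{20}
\]
if $\Lambda$ is large. This fixes $K$ and proves (A1).

On $S_{n+1}$ one has $|V_{n+1}-V_n|=O(\eta^{17})\le\eta_{n+1}^{10}/4$. Also $V_n=m_n+\eta_{n+1}^{10}$ on the boundary of $S_{n+1}$, and $S_{n+1}$ contains a point where $V_n=m_n$. This proves (A3).
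\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Let $\be_n$ minimise $V_n$ on $S_n$; in case (c) take $\be_n=0$. By (A3) it is a critical point of $V_n$, so $\lambda_n(\be_n)\to0$ by (\ref{grad}). Along a subsequence, $\be_n\to\be_0\in\bigcap_kS_k$. By (A2) and dominated convergence, $b_n(\cdot;\be_n)$ tends to $b=\sum_kv_k(\cdot;\be_0)$ in the norm $\|\cdot\|_{w_\infty}$, and $b_n''(\cdot;\be_n)$ tends to $b''$. By (A1), $\be_0+b$ is a solution, and $\|b\|_{w_\infty}\le\sum_k\eta_k^{17}\le2^{-n_0}$. In case (c) every $v_k$ is holomorphic in $f$ and the convergence is uniform.
\end{proof}

\section{Necessity of Hypothesis \ref{h1}: part 1}\label{sec:n1}

Consider the convex cones $\Gamma_j=\{x\in\RR^d:2x_j\ge|x|\}$, and let $\Gamma_j^*$ be the set of non-zero integer points of $\Gamma_j$. For $s>0$ put
\begin{equation}\label{family}
f(\al,\be)=(a_+g_++a_-g_-)(\al+\be\uu_j),\qquad g_\pm(\al)=\sum_{\mu\in\Gamma_j^*}\ee^{-s\mu_j}\ee^{\pm\ii\mu\cdot\al}.
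\end{equation}
This function is real when $a_-=\bar a_+$.

Take $a_-=0$ and $a_+=-a<0$, and let the frequency vector be a rationally independent $\tom$. The formal solution in powers of $a$ then has Fourier coefficients $b_\nu=-\ii z_\nu$, for $\nu\in\Gamma_j^*$. The numbers $z_\nu>0$ are given by the finite recursion
\begin{equation}\label{rec}
(\tom\cdot\nu)^2z_\nu=a\sum_{p\ge0}\ \sum_{\mu+\nu^1+\dots+\nu^p=\nu}\ee^{-s\mu_j}\frac{\mu_j^{p+1}}{p!}\,z_{\nu^1}\cdots z_{\nu^p},
\end{equation}
in which all vectors belong to $\Gamma_j^*$. The next lemma constructs seminorms from upper bounds on the $z_\nu$.

\begin{lemma}\label{l:tree}
Let $0<\s\le1$, $\s_1=\s/(4d+4)$, $7\le n<m$ and $a\ge2^{-n/4}$. Suppose that $|\tom\cdot\nu|\le2|\om\cdot\nu|$ for $|\nu|\le m/\s$, and that for every $j$
\begin{equation}\label{zb}
z_\nu\le\ee^{-(s-\s_1)\nu_j}\qquad\text{for all }\nu\in\Gamma_j\cap R_n(\om)\text{ with }|\nu|\le m/\s .
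\end{equation}
Then $\BB_{n,m}(\om)\le3\s$.
\end{lemma}

\begin{proof}
Fix $j$. Put $n_k=2^kn$ and $D_k=\{\nu\in\Gamma_j\cap R_{n_k}(\om):|\nu|\le m/\s\}$. Define $\psi_k=\psi_k^j$ on $\Gamma_j$ by $\psi_0=0$ and
\[
\psi_{k+1}(x)=\max\Big\{\psi_k(x^0)+\sum_{\nu\in D_k}\tau_\nu(\psi_k(\nu)+n_k)\Big\},
\]
where the maximum is over all decompositions $x=x^0+\sum_{\nu\in D_k}\tau_\nu(\nu+\uu_j)$ with $x^0\in\Gamma_j$ and $\tau_\nu\ge0$. The $\psi_k$ are values of linear programs. They are non-negative, positively homogeneous and concave, hence superadditive, and they increase with $k$.

\medskip\noindent\textbf{1.} We claim that every $x\in\Gamma_j$ can be written as $x=x^0+\sum_{i=1}^p(\nu^i+\uu_j)$, with $x^0\in\Gamma_j$, $\nu^i\in D_{k_i}$, $k_i<k$ and
\begin{equation}\label{round}
\sum_{i=1}^p\big(\psi_{k_i}(\nu^i)+n_{k_i}\big)\ge\psi_k(x)-dn_k .
\end{equation}
This is trivial for $k=0$. To pass from $k$ to $k+1$, choose an optimal decomposition with at most $d$ non-zero $\tau_\nu$. One exists because, for fixed $x^0$, the $\tau_\nu$ are subject to $d$ linear equations. Put $\tilde x=x-\sum\lfloor\tau_\nu\rfloor(\nu+\uu_j)\in\Gamma_j$. By superadditivity,
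\[
\psi_{k+1}(x)\le\sum\lfloor\tau_\nu\rfloor(\psi_k(\nu)+n_k)+\psi_k(\tilde x)+dn_k .
\]
Now apply the inductive assumption to $\tilde x$ and use $2n_k=n_{k+1}$.

\medskip\noindent\textbf{2.} Put $A(\nu)=\log z_\nu+s\nu_j$. We show by induction on $k$ that
\[
A(\nu)\ge\frac{\psi_k(\nu)+n_k}{d+1}\qquad\text{for }\nu\in D_k .
\]
Decompose $x=\nu$ as in step 1. The vector $\mu=x^0+p\uu_j$ lies in $\Gamma_j^*$ and $\mu_j\ge p$, so $\mu_j^{p+1}/p!\ge1$. Also $a/(\tom\cdot\nu)^2\ge2^{2n_k-2-n/4}\ge\ee^{n_k}$. Keeping one term of (\ref{rec}) and using (\ref{round}), we get
\[
A(\nu)\ge n_k+\sum_iA(\nu^i)\ge n_k+\frac{\psi_k(\nu)-dn_k}{d+1},
\]
as claimed. Together with (\ref{zb}) this gives
\begin{equation}\label{psib}
\psi_k(\nu)+n_k\le\s\nu_j/4\qquad\text{for }\nu\in D_k .
\end{equation}
By induction on $k$ it follows that $\psi_k(x)\le\s x_j/4$ on $\Gamma_j$.

\medskip\noindent\textbf{3.} Let $H_k(x)$ be the maximum of $\pm\s x_j-\psi_k^j(\pm x)$ over all $j$ and all signs with $\pm x\in\Gamma_j$. Then $\frac34\s|x|\le H_k(x)\le\s|x|$, and a maximising term has $\pm x_j\ge\frac34|x|$. Such a point $\pm x$ is interior to $\Gamma_j$. So near any $x\ne0$, $H_k$ is a maximum of convex functions. Being also even, positive and homogeneous, $H_k$ is a norm. Clearly $H_{k+1}\le H_k$.

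Let $\nu\in R_{n_k}(\om)$ with $|\nu|\le m/\s$. Replacing $\nu$ by $-\nu$ if necessary, we have $H_{k+1}(\nu)=\s\nu_j-\psi^j_{k+1}(\nu)$ for some $j$ with $\nu_j\ge\frac34|\nu|$. By (\ref{psib}), $\nu_j>3$. Put $\tau=1-3/\nu_j$. The vector $\nu-\tau(\nu+\uu_j)$ has $j$-th component at least $2$ and norm at most $4$, so it lies in $\Gamma_j$. Using (\ref{psib}) again,
\[
\psi^j_{k+1}(\nu)\ge\tau(\psi^j_k(\nu)+n_k)\ge\psi_k^j(\nu)+n_k-\s .
\]
Hence $H_k(\nu)-H_{k+1}(\nu)\ge n_k/2$.

Set $h_{n_k}=2H_k$ and interpolate linearly in the index. This sequence has cost $2\s$ and serves all pairs $(l,\nu)$ with $l\ge n$, $\nu\in R_l$ and $|\nu|\le m/\s$. By Remark \ref{r:cost}, the remaining pairs with $l<m$ are served at cost $\s$.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(i) in Theorem \ref{t:nec}]
Fix $\s\in(0,1]$, and take $s=\s_1$ and $\tom=\om$. Apply (iii) to (\ref{family}) with $a_\pm=\ee^{\pm\ii\phi}$. The coefficient $b^{(k)}$ is a trigonometric polynomial of degree at most $k$ in $\phi$. Its coefficient of $\ee^{\ii k\phi}$ is the $k$-th term of the formal solution for $a_+=1$, $a_-=0$.

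By Baire's theorem, $\sup|b^{(k)}|\le C^k$ for all $k$ and all $\phi$ in some interval. By the Remez inequality, a trigonometric polynomial of degree $k$ bounded by $1$ on an interval $I$ is bounded by $C_I^k$ everywhere. So the coefficient of $\ee^{\ii k\phi}$ is at most $C_1^k$, and we may take the same $C_1$ for all $j$. For $a=1/(2C_1)$ we get $z_\nu\le1$, which is (\ref{zb}). Lemma \ref{l:tree} gives $\BB_n\le3\s$ for large $n$.
\end{proof}

\section{Necessity of Hypothesis \ref{h1}: part 2}\label{sec:n2}

In this section we assume statement (ii) of Theorem \ref{t:nec} and prove (i).

\begin{lemma}
The vector $\om$ satisfies (\ref{R}).
\end{lemma}

\begin{proof}
Use (ii) with $h=\s|\cdot|$, $\xi=1$, $\kappa=1/2$ and $f=a\cos(\nu\cdot\al+\be)$, where $a=\e_0\ee^{-\s|\nu|-1}$. Then $\varphi(t)=(\om\cdot\nu)t+\be(t)$ is a motion of a pendulum with mean velocity $\om\cdot\nu\ne0$, hence a rotation. So $\be(t)$ has period $2\pi/|\om\cdot\nu|$, and the modes of $b$ are multiples of $\nu$. The bound on $b$ gives $|\dot\varphi|\le(1+2/\s)|\om\cdot\nu|$. Conservation of energy gives $\max\dot\varphi^2\ge4a$. Since $\s>0$ is arbitrary, (\ref{R}) follows.
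\end{proof}

Fix $\s\in(0,1]$. By Remark \ref{r:cost}, $\BB_{n,n+1}\le1/N_n$ and $\BB_{n,m+1}\le\BB_{n,m}+1/N_m$. Hence the next lemma implies, by induction on $m$, that $\BB_n\le3\s$ for large $n$. This completes the proof of Theorem \ref{t:nec}.

\begin{lemma}
If $n$ is large enough, then for all $m>n$ the bound $\BB_{n,m}\le4\s$ implies $\BB_{n,m}\le3\s$.
\end{lemma}

\begin{proof}
Constants may depend on $\s$, $d$ and $\om$, but not on $n$ or $m$. Put
\[
s_0=20K\s,\quad s=s_0+\frac{\s_1}2,\quad \xi=\frac{\s_1}4,\quad\kappa=1-\frac{\s_1}{8s_0},\quad h^j(x)=s_0\max\{|x_j|,|x|/2\}.
\]
On $\Gamma_j$ one has $h^j(x)=s_0x_j$. So the forcing (\ref{family}) satisfies $\|f\|_{h^j,\xi}\le C(|a_+|+|a_-|)$. Let $n_0=\lfloor n/100\rfloor$ and $p=qm$, where the integer $q\ge2/\s$ will be fixed in step 2, independently of $n$ and $m$.

\medskip\noindent\textbf{1.} \emph{A nearby frequency vector.} The series $\sum_{\nu\ne0}|\nu|^{-d-1}$ converges. The usual measure estimate therefore gives $\tom$ such that
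\[
\sum_i|\tom_i-\om_i|\le2^{-2p},\qquad|\tom\cdot\nu|\ge c\,2^{-2p}|\nu|^{-d}\quad\text{for all }\nu\ne0 .
\]
By (\ref{R}), $N_m>p$ for large $n$. So for $0<|\nu|\le p$ we have $|\om\cdot\nu|>2^{-m}$, and $|\tom\cdot\nu|$ is within a factor $2$ of $|\om\cdot\nu|$.

If $k\le p$ and $\nu\in R_k(\tom)$, then $\nu\in R_{k-1}(\om)$ or $|\nu|\ge2^p$. The pairs with $n<k\le m$ and $\nu\in R_{k-1}(\om)$ are served at any cost larger than $4\s$, by shifting a sequence for $\om$. Every other pair with $k\ge n_0$ and $\nu\in R_k(\tom)$ has $|\nu|\ge\ell_k$, where
\[
\ell_k=\begin{cases}
\min\{N_{n_0-1},2^p\},& n_0\le k\le n,\\
2^p,& n<k\le m,\\
\min\{N_{m-1},2^p\},& m<k\le4p,\\
(c\,2^{k/2})^{1/d},& k>4p .
\end{cases}
\]
Here the $N_k$ refer to $\om$. By (\ref{R}), $\sum1/\ell_k\to0$ as $n\to\infty$, uniformly in $m$. Hence $\BB_{n_0}(\tom)<5\s$.

Let $h_k$ be a sequence of cost $5\s$ for $\tom$, and apply Proposition \ref{p:main} to $\tom$ with $w_k=\s|\cdot|+Kh_k\le h^j$. For the forcing (\ref{family}) we obtain a solution $\tilde b$ which is holomorphic in $|a_\pm|<a_0:=2^{-22n_0}$ and satisfies $\|\tilde b\|_{\s|\cdot|}\le2^{-n_0}$.

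\medskip\noindent\textbf{2.} \emph{Real forcings.} Let $a_-=\bar a_+$. For large $n$, (ii) gives a solution $u$ with frequency vector $\om$ and $\|u-\av u\|_{\kappa h^j}\le1$. We compare it with $\tilde b$.

For each constant $x$, the function $U(\al,x)=x+\tilde b(\al+x\uu_j)$ is a solution with frequency vector $\tom$. The map $x\mapsto U(\al,x)$ is $O(2^{-n_0})$-close to the identity on a fixed complex strip. Hence $u(\al)=U(\al,x(\al))$, where $x-\av x$ is holomorphic and uniformly bounded on a fixed complex strip.

In this step a prime denotes $\tom\cdot\partial_\al$. Then $u''+\partial_\be f(\cdot,u)=O(2^{-2p})$. Let $\phi=\partial_xU$ and $\chi=\partial_x^2U$, both evaluated at $(\al,x(\al))$. The chain rule gives
\[
\phi\,\big(u''+\partial_\be f(\cdot,u)\big)=(\phi^2x')'-\phi\chi\,(x')^2 .
\]
Multiply by $x-\av x$ and average. Since $\phi-1$ and $\chi$ are small, we obtain $\av{(x')^2}\le C2^{-2p}$.

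So the Fourier coefficients of $x$ with $0<|\nu|\le p$ are at most $C2^{m-p}$. Those with $|\nu|>p$ are bounded by analyticity. Thus $\sup|x-\av x|\le C\ee^{-c_1p}$, with $C$ and $c_1>0$ independent of $q$. Fix $q$ with $c_1q\ge s_0/\s+1$. The coefficients of $U(\cdot,\av x)$ with $\nu\ne0$ have modulus $|\tilde b_\nu|$. Therefore, for large $n$,
\begin{equation}\label{realb}
|\tilde b_\nu|\le|u_\nu|+C\ee^{-c_1p}\le2\ee^{-\kappa s_0\nu_j}\qquad\text{for }\nu\in\Gamma_j^*,\ |\nu|\le m/\s .
\end{equation}

\medskip\noindent\textbf{3.} \emph{Complex forcings.} Write $a_\pm=t_1\pm\ii t_2$. The coefficient $\tilde b_\nu$ is holomorphic and bounded by $1$ for $|t_1|,|t_2|<a_0/2$, and it satisfies (\ref{realb}) for real $t_1,t_2$. Apply the two-constants theorem in each variable. It gives $\varrho=\varrho(\kappa)>0$ such that, for $|t_1|,|t_2|\le\varrho a_0$ and for $\nu\in R_n$ as in (\ref{realb}),
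\[
|\tilde b_\nu|\le\big(2\ee^{-\kappa s_0\nu_j}\big)^\kappa\le2\ee^{-(s_0-\s_1/4)\nu_j}\le\ee^{-(s-\s_1)\nu_j}.
\]
The last inequality holds because $\nu_j\ge N_n/2$ is large. Take $a=\varrho a_0$, $t_1=-a/2$ and $t_2=\ii a/2$. Then $a_+=-a$ and $a_-=0$, so $|\tilde b_\nu|=z_\nu$. Moreover $a\ge2^{-n/4}$ for large $n$. Lemma \ref{l:tree} now gives $\BB_{n,m}\le3\s$.
\end{proof}

\section{Proof of Theorem \ref{t:counter}}\label{sec:c}

It suffices to take $r=2$, since further rotators can be left unforced. We build a forcing for which every possible value of $\be_0$ leads to a resonant oscillation.

Fix an even integer $k\ge4$, large in terms of $h$ and $\kappa$. Choose real trigonometric polynomials $P,T,T_0,T_1,T_2$ of one variable such that $F=dP/dx$ vanishes only at $0$ and $\pi$, and
\begin{align*}
F(x)&=x^{k-1}+O(x^k),& F(\pi+x)&=-x+O(x^k),\\
T(x)&=O(x^{k+1}),& T(\pi+x)&=x+O(x^{k+1}),\\
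T_l(x)&=x^l+O(x^{k+1}),& T_l(\pi+x)&=O(x^{k+1}).
\end{align*}
For $F$ one can take $\sin x\,(1-\cos x)^{k/2-1}\,q(\cos x)$, where $q$ is a polynomial, positive on $[-1,1]$, with suitable jets at $\pm1$.

By Dirichlet's theorem $N_n=O(2^n)$, so $N_{n+1}\le4N_n$ for infinitely many $n$. For such an $n$, let $\bar\nu$ be a shortest vector of $R_{n+1}$ and put $\lambda=(\om\cdot\bar\nu)^2$. Then
\begin{equation}\label{gap}
|(\om\cdot\mu)^2-\lambda|\ge\lambda\qquad\text{for all }\mu\in\ZZ^d\text{ with }|\mu|<|\bar\nu|/4 .
\end{equation}
Next choose $\nu$ with $\om\cdot\nu$ so small, and of such a sign, that $\zeta^2:=(\om\cdot\nu)(\om_1-\om\cdot\nu)$ lies in $(0,\lambda^4)$. Put
\[
A(\al)=\zeta\begin{pmatrix}\cos\al_1&\sin\al_1\\ \sin\al_1&-\cos\al_1\end{pmatrix},\qquad D=\partial-A,\qquad D^*D=-\partial^2+A'+A^2 .
\]
In the variable $z=u_1+\ii u_2$, one has $Dz=z'-\zeta\ee^{\ii\al_1}\bar z$. So $D$ acts on each pair $(z_\mu,\overline{z_{\uu_1-\mu}})$ as a $2\times2$ matrix, with determinant
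\begin{equation}\label{det}
(\om\cdot\mu)(\om_1-\om\cdot\mu)-\zeta^2=\big(\om\cdot(\mu-\nu)\big)\big(\om\cdot(\uu_1-\mu-\nu)\big).
\end{equation}
Hence there is a real vector function $\psi$ with $D\psi=0$ and $\av{|\psi|^2}=1$, whose modes are $\pm\nu$ and $\pm(\uu_1-\nu)$.

Let $\delta=\lambda\ee^{-h(\nu)}$. Obtain $\Pi$ from the polynomial $\frac12\be\cdot(A'+A^2)\be-\delta\psi\cdot\be$ by replacing each monomial $\be_1^l\be_2^m$ with $T_l(\be_1)T_m(\be_2)$. Define
\[
-f=\lambda\sum_{i=1}^2\Big(P(\be_i)+\ee^{-h(\bar\nu)}\cos(\bar\nu\cdot\al)\,T(\be_i)\Big)+\Pi(\al,\be).
\]
Then $\|f\|_{h,\xi}=O(\lambda)$, which tends to $0$ as $n\to\infty$.

Suppose that along a sequence $n\to\infty$ there are solutions $u=\be_0+b$ with $\|b\|_{\kappa h}\le1$. By the equation each Fourier coefficient of $b$ tends to $0$, so $b\to0$ uniformly. Averaging the equation and dividing by $\lambda$ gives $F(\be_{0,i})\to0$ for $i=1,2$. Along a subsequence, and modulo $2\pi$, one of the two cases below occurs. In both, $\gamma>0$ depends only on $h$ and $\kappa$.

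\medskip\noindent\textbf{1.} \emph{For some $i$, $x=u_i-\pi$ tends to $0$ uniformly.} Then
\[
-x''-\lambda x+\lambda\ee^{-h(\bar\nu)}\cos(\bar\nu\cdot\al)=O(\lambda|x|^k).
\]
By (\ref{gap}), the modes of $x$ with $|\mu|<|\bar\nu|/4$ have $L^2$ norm $O(\|x\|_\infty^{k-1}\|x\|_{L^2})\le\frac12\|x\|_{L^2}$. The moduli of the other coefficients sum to at most $\ee^{-\gamma|\bar\nu|}$. Hence $\|x\|_{L^2}\le2\ee^{-\gamma|\bar\nu|}$ and $\|x\|_\infty=O(|\bar\nu|^d\ee^{-\gamma|\bar\nu|})$. But the mode $\bar\nu$ of the equation gives $\ee^{-h(\bar\nu)}=O(\|x\|_\infty^k)$. This is impossible if $k$ is large.

\medskip\noindent\textbf{2.} \emph{$u$ tends to $0$ uniformly.} Then
\[
D^*Du+\lambda G=\delta\psi,\qquad G_i=u_i^{k-1}+O(|u|^k),
\]
so $u\cdot G\ge0$. Pairing with $u$ gives $\|Du\|_{L^2}^2\le\delta$. By (\ref{det}) and (\ref{R}), the coefficients of $u$ with $|\mu|\le|\nu|/2$ are at most $\delta^{1/2}\ee^{o(|\nu|)}$. Therefore
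\[
\|u\|_\infty\le\ee^{-h(\nu)/2+o(|\nu|)}+\ee^{-\gamma|\nu|}.
\]
Pairing with $\psi$ gives $\ee^{-h(\nu)}=O(\|u\|_\infty^{k-1})$. Again this is impossible if $k$ is large. \qed

\appendix
\section{Proof of Theorem \ref{t:arith}}

Bryuno vectors satisfy Hypothesis \ref{h1} by Remark \ref{r:cost}. Conversely, let $d=2$ and assume Hypothesis \ref{h1}. Take $\zeta\perp\om$ with $|\zeta|=1$. A shortest vector of $R_k$ has the form $a\zeta+O(2^{-k})$, with $|a|\le2N_k$ for large $k$. Hence
\[
1\le2N_k\big(h_k(\zeta)-h_{k+1}(\zeta)\big)+O(2^{-k}).
\]
Dividing by $N_k$ and summing gives $\sum1/N_k<\infty$.

Now let $d\ge3$, and let $\|\cdot\|$ be the Euclidean norm. Divide the integers $j\ge1$ into consecutive blocks labelled $i=2,3,\dots$, the block $i$ having $i$ elements. Put $\delta_j=1/(i^2\log i)$ for $j$ in block $i$, so that $\sum_j\delta_j=\infty$. We construct $\om$ and primitive vectors $\nu^j$ with the following properties, where $m_j=\lfloor\delta_j\|\nu^j\|\rfloor$ and $m_0=1$.
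\begin{enumerate}
\item[(B1)] $\frac23\,2^{-m_j}\le|\om\cdot\nu^j|\le2^{-m_j}$.
\item[(B2)] $m_j\ge2m_{j-1}$ and $\|\nu^j\|\ge m_{j-1}^2$.
\item[(B3)] The lines spanned by two vectors of block $i$ make an angle larger than $1/i$.
\item[(B4)] $|\om\cdot\mu|\ge\ee^{-\sqrt{\|\mu\|}}$ if $\mu$ is not a multiple of any $\nu^j$.
\end{enumerate}

\noindent\textbf{1.} \emph{Construction.} Suppose that $\om^{j-1}$ is Diophantine with exponent $d$ and satisfies (B1) and (B4) strictly, with respect to $\nu^1,\dots,\nu^{j-1}$. For $\om^0$ take a large multiple of a Diophantine vector.

Choose a line orthogonal to $\om^{j-1}$ which makes an angle larger than $1/i$ with the earlier vectors of the current block $i$. This is possible because $d\ge3$: on a projective line of length $\pi$, each earlier vector excludes an arc of length at most $2/i$. Take integer points tending to infinity at bounded distance from this line, and divide them by their greatest common divisors. This gives primitive vectors $\nu$ whose directions tend to the line, with $|\om^{j-1}\cdot\nu|$ bounded. Their lengths tend to infinity, because $\om^{j-1}$ is rationally independent.

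Take such a $\nu$ as $\nu^j$, with $\rho=1/\|\nu\|$ very small. Choose $\om^j$ uniformly at random subject to two conditions: $\frac23\,2^{-m_j}<\om^j\cdot\nu<2^{-m_j}$, and the projections of $\om^j$ and $\om^{j-1}$ on $\nu^\perp$ differ by less than $\rho$. Then $\|\om^j-\om^{j-1}\|=O(\rho)$.

For $\|\mu\|\le\rho^{-1/(d+2)}$ the divisors change by a factor which tends to $1$ uniformly as $\rho\to0$. So the strict inequalities persist for these $\mu$. If $\mu$ is longer and not parallel to $\nu$, its projection on $\nu^\perp$ has length at least $\rho$. The strict form of (B4) then fails for $\mu$ with probability $O(\rho^{-2}\ee^{-\sqrt{\|\mu\|}})$, and the sum of these probabilities tends to $0$ with $\rho$. Almost every vector is Diophantine with exponent $d$. So the induction continues, with $\|\om^j-\om^{j-1}\|\le2^{-j}$. The limit $\om$ satisfies (B1)--(B4).

\medskip\noindent\textbf{2.} \emph{The vector $\om$ is not Bryuno.} Indeed,
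\[
\sum_k\frac1{N_k}\ge\sum_j\frac{m_j-m_{j-1}}{\|\nu^j\|}\ge\frac14\sum_j\delta_j=\infty .
\]

\noindent\textbf{3.} \emph{The vector $\om$ satisfies Hypothesis \ref{h1}.} Let $m_{j-1}<k\le m_j$. By (B1), (B2) and (B4), every vector of $R_k$ is a multiple of $\nu^j$ or has length at least $(k\log2)^2$. By Remark \ref{r:cost} and homogeneity, it suffices to serve the pairs $(k,\nu^j)$ with $m_{j-1}<k\le m_j$, from some block on, at an arbitrarily small cost.

Given $\s>0$, choose $i_0$ with $\s\log i_0\ge6$ and $\sum_{i\ge i_0}1/(i^2\log i)\le\s/2$. Put $\varrho_{i_0}=\s$ and $\varrho_{i+1}=\varrho_i-1/(i^2\log i)$. Let $a_j(k)$ be the number of integers smaller than $k$ in $(m_{j-1},m_j]$, so that $a_j(k)\le\delta_j\|\nu^j\|$. If $k$ lies in one of the intervals $(m_{j-1},m_j]$ of a block $i\ge i_0$, let $h_k$ be the support function of
\[
\mathcal K_k=\big\{y:\ \|y\|\le\varrho_i,\ \ |y\cdot\nu^j|\le\varrho_i\|\nu^j\|-a_j(k)\ \text{ for all $j$ in block $i$}\big\}.
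\]
This body contains the ball of radius $\varrho_{i+1}$, which is the first body of the next block. So the $h_k$ are non-increasing.

We have $\varrho_i\cos(1/i)\le\varrho_i-\s/(6i^2)\le\varrho_{i+1}$. By (B3), the multiple of $\nu^j$ at which the $j$-th constraint is an equality therefore belongs to $\mathcal K_k$. Hence $h_k(\nu^j)=\varrho_i\|\nu^j\|-a_j(k)$. This drops by at least $1$ from $k$ to $k+1$ whenever $m_{j-1}<k\le m_j$. The cost of the sequence is $\sqrt d\,\s$. \qed

\begin{thebibliography}{99}

\bibitem{AC} F. Argentieri, L. Corsi, \emph{On the linearization of analytic diffeomorphisms of the torus}, arXiv:2404.04410.

\bibitem{BG} A. Berretti, G. Gentile, \emph{Bryuno function and the standard map}, Comm. Math. Phys. 220 (2001), 623--656.

\bibitem{B} A. Bounemoura, \emph{Some remarks on the optimality of the Bruno--R\"ussmann condition}, Bull. Soc. Math. France 147 (2019), 341--353.

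\bibitem{Ch} C.-Q. Cheng, \emph{Birkhoff--Kolmogorov--Arnold--Moser tori in convex Hamiltonian systems}, Comm. Math. Phys. 177 (1996), 529--559.

\bibitem{CLGMM} N. Chevallier, J. Lopes Dias, J.P. Gaiv\~ao, A. Marnat, N. Moshchevitin, \emph{Brjuno condition through best approximations and the linearization problem}, arXiv:2607.25610.

\bibitem{CG1} L. Corsi, G. Gentile, \emph{Response solutions for arbitrary quasi-periodic perturbations with Bryuno frequency vector}, arXiv:1011.0933.

\bibitem{CG2} L. Corsi, G. Gentile, \emph{Resonant motions in the presence of degeneracies for quasi-periodically perturbed systems}, arXiv:1202.4264.

\bibitem{CG3} L. Corsi, G. Gentile, \emph{Resonant tori of arbitrary codimension for quasi-periodically forced systems}, arXiv:1403.2872.

\bibitem{D} A.M. Davie, \emph{The critical function for the semistandard map}, Nonlinearity 7 (1994), 219--229.

\bibitem{K} H. Koch, \emph{A renormalization group for Hamiltonians, with applications to KAM tori}, Ergodic Theory Dynam. Systems 19 (1999), 475--521.

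\bibitem{PM} R. P\'erez-Marco, \emph{Total convergence or general divergence in small divisors}, Comm. Math. Phys. 223 (2001), 451--464.

\bibitem{PK} P. Plotnikov, I. Kuznetsov, \emph{Kolmogorov's theorem for low-dimensional invariant tori of Hamiltonian systems}, arXiv:1506.00383.

\bibitem{P} J. P\"oschel, \emph{KAM \`a la R}, Regul. Chaotic Dyn. 16 (2011), 17--23.

\bibitem{SZ} D. Salamon, E. Zehnder, \emph{KAM theory in configuration space}, Comment. Math. Helv. 64 (1989), 84--132.

\bibitem{T} F. Trujillo, \emph{Surviving lower dimensional invariant tori of a resonant torus with any number of resonances}, arXiv:2109.10064.

\bibitem{Y} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}

\end{document}
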